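\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[The standard coalescent with Brownian rates]{The standard stochastic coalescent with Brownian collision rates -- uniqueness and convergence from dust}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the Marcus--Lushnikov process in which particles merge at Smoluchowski's Brownian rate. We address a question of Aldous: can the process be started, in exactly one way, from a dust of infinitesimal particles? We prove that it can. Finite systems of unit mass whose largest initial particle tends to zero converge to one limit process, and their marginals converge at a polynomial rate. In particular, the time of complete coagulation has a universal limit law. The proof compares mean-field solutions in the dual of a weighted $C^{1,1}$ space, where the initial condition is forgotten. A first-order estimate then shows that errors are amplified too slowly for the fluctuations of the early stages to matter. To our knowledge, this is the first uniqueness theorem for a standard coalescent with a non-solvable kernel.
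\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Stochastic coalescents are Markov processes in which any two particles, of masses $x$ and $y$, merge at rate $K(x,y)$ \cite{Ma,Lu}. While the particles are numerous, their distribution follows Smoluchowski's equation
\begin{equation}\label{smol}
\frac{d}{dt}\la f_t,\phi\ra=\frac12\iint K(x,y)\,D\phi(x,y)\,f_t(dx)f_t(dy),
\end{equation}
where $D\phi(x,y)=\phi(x+y)-\phi(x)-\phi(y)$. The original example \cite{Sm} describes spheres that move by Brownian motion:
\begin{equation}\label{kernel}
K(x,y)=\tfrac12\big(x^{1/3}+y^{1/3}\big)\big(x^{-1/3}+y^{-1/3}\big).
\end{equation}
The passage from particles to \eqref{smol} is well understood, including rates and fluctuations \cite{No,CF,Ko,CB}. It says nothing, however, about the last stage of coagulation, when all the mass is held by a few random clusters.

For the solvable kernels $2$, $x+y$ and $xy$, the stage of large random clusters is described by a canonical process emerging from dust, called the \emph{standard coalescent} \cite{Ki,AP,Al97}. Among the open problems of his survey \cite{Al99}, Aldous asked for such processes for general kernels, and for their connection with self-similar solutions of \eqref{smol}. Coalescents with infinitely many particles of positive mass were later constructed for wide classes of kernels \cite{Fo1,FLo}. The closest result to ours is due to Fournier \cite{Fo2}, who obtained by compactness a process starting from dust when $K$ is comparable to $x^\lambda+y^\lambda$, $0<\lambda<1$. As far as we know, uniqueness of a standard coalescent and convergence of the finite systems have not been proved for any non-solvable kernel.

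In this paper we settle the problem for the kernel \eqref{kernel}. We prove that the standard coalescent exists and is unique, that it attracts all finite systems with small initial particles, and that its behaviour as $t\to0$ is given by a self-similar solution of \eqref{smol}. For example, take $N$ monomers with pair rates $K/N$. Then the cluster masses divided by $N$, observed at times $Nt$, converge in law.

There are two difficulties. First, the mean-field equation has to forget the shape of the dust. Self-similar profiles exist for many kernels \cite{FL05,EMR}, and their uniqueness or stability is known in solvable and perturbative cases \cite{MP,Th,CT}, which do not include \eqref{kernel}. Second, even a perfect mean-field theory locates a system of $n$ particles only up to a relative error $n^{-1/2}$. That error then passes through all the remaining scales, and it could be amplified on the way.

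For the first difficulty we use the main idea of Skrzeczkowski's work on structured population models \cite{Sk}, which builds on \cite{GHLS}. When the flat metric is too rigid, one compares measure solutions in the dual of $C^{1+\alpha}$. The estimates are moved to the dual equation and iterated over short time steps, with careful control of the constant in each step. We do this with $\alpha=1$ and a time-dependent weight. Second derivatives of the dual coagulation equation were estimated on bounded time intervals in \cite{Ko}, and related contractions for solvable kernels appear in \cite{CLT}. For the second difficulty we use a metric from \cite{FL06,Fo1}. We show that it amplifies relative errors by at most $n^{1/3+1/14}$, and $\frac13+\frac1{14}<\frac12$.

Section \ref{s2} collects notation and basic facts on \eqref{smol}. Section \ref{s3} contains the mean-field estimate (Theorem \ref{mf}). In Section \ref{s4} we state and prove the main results (Theorems \ref{main} and \ref{lln}), and Section \ref{s5} discusses them. One elementary computation is postponed to Appendix \ref{app}.

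\section{Review of basic facts}\label{s2}

\subsection{Configurations and metrics}
From now on $K$ is given by \eqref{kernel}. It is homogeneous of degree zero, and
\begin{equation}\label{Kb}
2\le K(x,y)=1+\tfrac12\big((x/y)^{1/3}+(y/x)^{1/3}\big)\le (x/y)^{1/3}+(y/x)^{1/3}.
\end{equation}
For a nonnegative measure $f$ on $(0,\infty)$ let $M_b(f)=\la f,x^b\ra$. Unless stated otherwise, measures have unit mass, $M_1=1$. H\"older's inequality then gives
\begin{equation}\label{hol}
M_b\le M_0^{1-b}\ \ (0\le b\le1),\qquad M_b\le M_2^{b-1}\ \ (1\le b\le 2),\qquad M_{1/3}\ge M_2^{-2/3}.
\end{equation}
The letter $C$ denotes a numerical constant, except where we say otherwise.

Let $\Sc_n$ be the set of measures $\mu=\sum_{i=1}^n\delta_{x_i}$ with $x_i>0$ and $\sum x_i=1$, with the topology of convergence of the masses. Let $\Sc$ be the topological disjoint union of the $\Sc_n$. The \emph{coalescent} is the Markov chain on $\Sc$ with generator
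\[
\LL\Phi(\mu)=\sum_{i<j}K(x_i,x_j)\big(\Phi(\mu^{ij})-\Phi(\mu)\big),\qquad \mu^{ij}=\mu+\delta_{x_i+x_j}-\delta_{x_i}-\delta_{x_j}.
\]
Its semigroup is denoted by $P_t$. Since $M_2(\mu)\le\max x_i\le M_2(\mu)^{1/2}$, a configuration is close to dust exactly when $M_2$ is small.

We use two metrics. The first is Zolotarev's \cite{Zo}:
\[
\zeta(f,\tilde f)=\sup\{\la f-\tilde f,\phi\ra:\ \phi(0)=0,\ |\phi''|\le1\}.
\]
The second comes from \cite{FL06,Fo1}. With $\omega(x)=\frac23x^{-1/3}$,
\begin{align*}
d(f,\tilde f)&=\sup\{\la f-\tilde f,\phi\ra:\ \phi(0)=0,\ |\phi'|\le\omega\}\\
&=\int_0^\infty\omega(x)\,\big|f((x,\infty))-\tilde f((x,\infty))\big|\,dx .
\end{align*}
Clearly $d(f,\tilde f)\le M_{2/3}(f)+M_{2/3}(\tilde f)$. For two configurations, $d$ equals the minimum of $\sum|x_i^{2/3}-\tilde x_i^{2/3}|$ over all pairings, after padding with zeros. If $\phi(0)=0$ and $|\phi'|\le\omega$, then
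\begin{equation}\label{J}
|D\phi(x,y)|\le J(x,y):=(x\wedge y)^{2/3}+(x+y)^{2/3}-(x\vee y)^{2/3}\le2(x\wedge y)^{2/3},
\end{equation}
and $KJ\le4(xy)^{1/3}$.

At time $t$ typical masses are of order $t$. For a family $(f_t)$ we therefore define $\hat f_t$ by $\la\hat f_t,\phi\ra=t\la f_t,\phi(\cdot/t)\ra$. Then
\[
M_b(\hat f_t)=t^{1-b}M_b(f_t),\qquad d(\hat f_t,\hat g_t)=t^{1/3}d(f_t,g_t).
\]

\subsection{Measure solutions to Smoluchowski's equation}
For $x_0>0$ we have $K\le C(x_0)(x+y)$ on $[x_0,\infty)^2$. Hence the following classical result applies (see \cite[Theorem 2.1]{No}, and \cite{BLL} for the propagation of moments).

\begin{thm}
Let $f_0$ be a nonnegative measure of unit mass with compact support in $[x_0,\infty)$. Then \eqref{smol} has a unique global mass-conserving solution. It is supported in $[x_0,\infty)$, and all its moments are locally bounded in time. Equation \eqref{smol} holds, with continuous right-hand side, for every Borel function $\phi$ of polynomial growth on $[x_0,\infty)$.
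\end{thm}

We call these solutions \emph{regular}. We need explicit bounds for their moments. The first ones follow by comparing with $K=2$ through the transform used in \cite{MP}.

\begin{lem}\label{mom}
Let $f$ be regular with $M_2(f_0)\le\eta$, and put $m_b=M_b(\hat f_t)$. For all $t>0$,
\begin{gather}
m_b\le\Gamma(1+b)\ \ (0\le b\le1),\qquad m_{4/3}\ge\Gamma(7/3),\label{m1}\\
t\,\frac{d}{dt}\log m_{4/3}\le-\frac13+0.52\,\frac{m_{2/3}^2}{m_{4/3}},\qquad M_2(f_t)\le C(\eta+t).\label{m2}
\end{gather}
There is a numerical constant $C_0$ such that $m_{4/3}\le1.28$ and $m_2\le2.16$ for $t\ge C_0\eta$.
\end{lem}

\begin{proof}
Since $K\ge2$, the function $u=\la f_t,1-e^{-px}\ra$ satisfies $\dot u\le-u^2$ and $u(0)\le p$. Hence $u\le p/(1+tp)$, which is the transform of the density $t^{-2}e^{-x/t}$. Letting $p\to\infty$ gives $m_0\le1$. The power $x^b$ is a positive mixture of the functions $1-e^{-px}$ for $0<b<1$, and of the functions $e^{-px}-1+px$ for $1<b<2$. This proves \eqref{m1}.

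Next we claim that
\[
K(x,y)\big((x+y)^{4/3}-x^{4/3}-y^{4/3}\big)\le1.04\,(xy)^{2/3}.
\]
By homogeneity assume $x^{1/3}+y^{1/3}=1$, and put $q=(xy)^{1/3}\le\frac14$. The left side divided by $(xy)^{2/3}$ equals
\[
\big((1-3q)^{4/3}-1+4q-2q^2\big)/(2q^3).
\]
This is a power series in $q$ with positive coefficients. It is therefore largest at $x=y$, where it equals $2(2^{4/3}-2)<1.04$. Consequently $\dot M_{4/3}\le0.52M_{2/3}^2$, which is the first part of \eqref{m2}.

As $\Gamma(5/3)^2<0.815$, integration gives $M_{4/3}\le\eta^{1/3}+1.272\,t^{1/3}$. Finally $\dot M_2=1+M_{2/3}M_{4/3}$, so
\[
M_2\le\eta+1.36\,\eta^{1/3}t^{2/3}+2.15\,t .
\]
The remaining assertions follow.
\end{proof}

\section{The dual equation and the mean-field problem}\label{s3}

For two regular solutions put $\nu_t=f_t-\tilde f_t$ and $\bar f_t=\frac12(f_t+\tilde f_t)$. By the symmetry of $K\,D\phi$,
\begin{equation}\label{dual}
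\frac{d}{dt}\la\nu_t,\phi\ra=\la\nu_t,\A_t\phi\ra,\qquad \A_t\phi(x)=\int K(x,y)D\phi(x,y)\,\bar f_t(dy).
\end{equation}
The result of this section is the following.

\begin{thm}\label{mf}
Let $\gamma=\frac1{15}$. If $f$ and $\tilde f$ are regular and their initial second moments are at most $\eta$, then
\[
\zeta(f_t,\tilde f_t)\le C\,t\,(\eta/t)^{\gamma}\qquad\text{for }t\ge C_0\eta .
\]
\end{thm}

\begin{ex}
The constant kernel shows why two derivatives are needed. If $K$ is replaced by $2$, then
\[
(\A_t\phi)^{(j)}(x)=2\int\big(\phi^{(j)}(x+y)-\phi^{(j)}(x)\big)\bar f_t(dy),\qquad j=1,2 .
\]
So bounds on $\phi'$ and on $\phi''$ both propagate without growth. Now take two measures of unit mass living on sizes of order $\eta$. Their distance is typically of order $1$ when tested against $|\phi'|\le1$, but at most of order $\eta$ when tested against $|\phi''|\le1$. Only the second estimate is useful as $\eta\to0$.
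\end{ex}

For the kernel \eqref{kernel}, the derivatives of $K$ produce additional terms. They have no sign, and they are singular as $x/y\to0$. We control them by a weight and by a second bound on the test function. Put
\[
\T_1\phi=\phi'',\qquad \T_2\phi=(\phi/x)' .
\]
Both operators annihilate $\phi(x)=x$, which is also annihilated by $\nu_t$.

\subsection{Effect of one collision on a test function}
The next lemma is proved in Appendix \ref{app}. It uses the numbers
\[
(p_1,q_1,u_1,v_1)=(\tfrac13,\ 0.06,\ 0.25,\ 1.7),\qquad (p_2,q_2,u_2,v_2)=(0,\ 0.09,\ 0.56,\ 2.5).
\]

\begin{lem}\label{one}
Let $I=[x_0,\infty)$ and $\Omega(x)=\alpha+\beta x^{-3/2}$ with $\alpha,\beta\ge0$. Suppose that $\phi'$ is locally Lipschitz on $I$ and that $|\T_1\phi|,|\T_2\phi|\le\Omega$. Fix $y\in I$ and put $\Theta=K(\cdot,y)D\phi(\cdot,y)$. Then for $j=1,2$ and almost every $x\in I$,
\[
|\T_j\Theta(x)+\kappa_j\T_j\phi(x)|\le\kappa_j\Omega(x)+G_j(x,y).
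\]
Here $\kappa_j$ depends only on $r=y/x$, $0\le\kappa_j\le2K(x,y)$, and
\[
G_j(x,y)=\alpha\big(p_j+q_jr^{3/2}\big)+\beta x^{-3/2}\Big(u_j-v_j\frac{r}{1+r}\Big).
\]
\end{lem}

\subsection{A time-dependent weight}
Let $T=C_0\eta$. For $t\ge T$ define
\[
\Omega_t(x)=t^{\gamma-1}\big(1+c(t)(x/t)^{-3/2}\big),\qquad c(t)=\tfrac12(m_{4/3}\tilde m_{4/3})^{3/2},
\]
where $m_b$ and $\tilde m_b$ are the rescaled moments of $f$ and $\tilde f$. Since $\Gamma(7/3)>1.19$, Lemma \ref{mom} gives $0.84\le c\le1.05$.

\begin{lem}\label{super}
Let $G_j$ be associated with $\Omega_t$ as in Lemma \ref{one}. For $t\ge T$, $x>0$ and $j=1,2$,
\[
\partial_t\Omega_t(x)+\int G_j(x,y)\,\bar f_t(dy)\le-\frac{\Omega_t(x)}{100\,t}.
\]
\end{lem}

\begin{proof}
Put $\xi=x/t$ and $\sigma=m_{2/3}^2/m_{4/3}$, and define $\tilde\sigma$ in the same way. Since $m_{2/3}m_{4/3}\ge1$, Lemma \ref{mom} gives
\[
0.476\le m_{4/3}^{-3}\le\sigma\le0.685,\qquad m_0\le1,\qquad m_{3/2}\le1.47 .
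\]
It also gives $m_{1/3}\le\frac34m_{4/3}$, because $\Gamma(4/3)=\frac34\Gamma(7/3)$, and
\[
t\dot c/c\le\tfrac12\big((1.56\sigma-1)+(1.56\tilde\sigma-1)\big).
\]
By the Cauchy--Schwarz inequality,
\[
t\int\frac{y}{x+y}f_t(dy)\ge\frac{m_{2/3}^2}{\xi m_{1/3}+m_{4/3}}\ge\frac{\sigma}{1+\frac34\xi}\ge\sigma\Big(\frac78-\frac{27}{64}\xi^{3/2}\Big).
\]
The last step holds because $(1+\frac34\xi)^{-1}$ is a convex function of $\xi^{3/2}$; we used its tangent at $\xi=\frac49$. Moreover,
\[
t^{2-\gamma}\partial_t\Omega_t=\gamma-1+c\,\xi^{-3/2}\big(\gamma+\tfrac12+t\dot c/c\big).
\]
Hence $t^{2-\gamma}$ times the left side of the assertion is at most the average, over the two solutions, of $X_j+Y_j\xi^{-3/2}$, where
\begin{align*}
X_j&=\gamma-1+p_j+\tfrac{27}{64}v_jc\,\sigma,\\
Y_j&=1.47q_j+c\big(\gamma-\tfrac12+u_j+(1.56-\tfrac78v_j)\sigma\big).
\end{align*}
The bounds on $c$ and $\sigma$ give
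\begin{gather*}
X_1\le-0.08,\qquad X_2\le-0.17,\\
Y_1\le0.0882-0.133c\le-0.02,\qquad Y_2\le0.1323-0.171c\le-0.011 .
\end{gather*}
So $X_j+Y_j\xi^{-3/2}\le-0.01(1+c\,\xi^{-3/2})$, as required.
\end{proof}

\subsection{Iteration in time and proof of Theorem \ref{mf}}

\begin{proof}[Proof of Theorem \ref{mf}]
Choose $x_0\le T$ so that $I=[x_0,\infty)$ contains the supports of both solutions. Let $B_t$ be the set of functions $\phi$ on $I$ with locally Lipschitz derivative and $|\T_1\phi|,|\T_2\phi|\le\Omega_t$. Put
\[
z(t)=\sup_{\phi\in B_t}\la\nu_t,\phi\ra .
\]
We show that $z$ is nonincreasing on $[T,\infty)$. In this argument constants may depend on the two solutions and, locally uniformly, on $t$.

After adding a multiple of $x$ we may assume that $\phi(T)=0$. Then $|\phi|\le Cx^2$, $|\phi'|\le Cx$ and $|\A_s\phi|\le Cx^{4/3}$. By the Arzel\`a--Ascoli theorem the supremum is attained. The function $z$ is continuous, by \eqref{dual} and because $\Omega_s/\Omega_t\to1$ uniformly as $s\to t$.

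Fix $t>T$ and a maximizer $\phi\in B_t$, and set $\phi_h=\phi+h\A_t\phi$. If $h$ is small, then
\[
h\int\kappa_j\,d\bar f_t\le Ch^{2/3}\le1\qquad\text{for }x\in[x_0,1/h].
\]
On this interval Lemmas \ref{one} and \ref{super} give
\begin{align*}
|\T_j\phi_h|&\le\Big(1-h\int\kappa_j\,d\bar f_t\Big)\Omega_t+h\int(\kappa_j\Omega_t+G_j)\,d\bar f_t\\
&\le\Omega_t-h\partial_t\Omega_t-\frac{h\Omega_t}{100t}\le\Omega_{t-h}.
\end{align*}
The last inequality holds for small $h$ uniformly in $x$, since the two coefficients of $\Omega_t$ are positive $C^1$ functions of $t$.

Let $\tilde\phi_h$ equal $\phi_h$ on $[x_0,1/h]$, and continue it by its tangent line. Beyond $1/h$ the second derivative vanishes and $x^2\T_2\tilde\phi_h$ is constant, while $x^2\Omega_{t-h}$ increases. Hence $\tilde\phi_h\in B_{t-h}$. Furthermore $|\tilde\phi_h-\phi_h|\le Cx^2\mathbf 1_{x>1/h}\le Ch^2x^4$. Using \eqref{dual} we obtain
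\[
z(t-h)\ge\la\nu_{t-h},\phi+h\A_t\phi\ra-Ch^2=z(t)+o(h).
\]
Thus the upper left Dini derivative of the continuous function $z$ is nonpositive everywhere, and $z$ is nonincreasing.

From here on constants are numerical again. If $\phi\in B_T$ and $\phi(T)=0$, then
\[
|\phi(x)|\le x\Big|\int_T^x\Omega_T\Big|\le CT^{\gamma-1}\big(x^2+Tx+T^{3/2}x^{1/2}\big).
\]
So $z(T)\le CT^\gamma$ by Lemma \ref{mom}. On the other hand, if $\phi(0)=0$ and $|\phi''|\le1$, then $|\T_2\phi|\le\frac12$ and $t^{\gamma-1}\phi\in B_t$. Therefore $t^{\gamma-1}\zeta(f_t,\tilde f_t)\le z(t)\le CT^\gamma$.
\end{proof}

We will use the theorem in the following form.

\begin{cor}\label{prof}
There is a solution $(f_t^*)_{t>0}$ of \eqref{smol}, for test functions in $C_c^1(0,\infty)$, such that $\hat f_t^*=F_*$ does not depend on $t$, $M_1(F_*)=1$ and $M_0(F_*)\le1$. Every regular solution satisfies
\begin{equation}\label{dprof}
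d(f_t,f_t^*)\le Ct^{-1/3}\big(M_2(f_0)/t\big)^{1/45},\qquad t>0 .
\end{equation}
Moreover, $d(f_s^*,f_t^*)\le2(t-s)s^{-4/3}$ for $s<t$.
\end{cor}

\begin{proof}
Let $\phi(0)=0$ and $|\phi'|\le\omega$. Extended by zero to negative $x$, the function $\phi$ is $\frac23$-H\"older with constant $1$. Convolution with a mollifier supported in $[0,\varepsilon]$ gives $\phi_\varepsilon$ with
\[
\phi_\varepsilon(0)=0,\qquad |\phi_\varepsilon-\phi|\le\varepsilon^{2/3},\qquad |\phi_\varepsilon''|\le C\varepsilon^{-4/3}.
\]
For the solutions in Theorem \ref{mf} we get $d\le2\varepsilon^{2/3}/t+C\varepsilon^{-4/3}\zeta$. The choice $\varepsilon^2=t\zeta$ yields
\[
d(f_t,\tilde f_t)\le Ct^{-1/3}(\eta/t)^{1/45}.
\]
This also holds for $t\le C_0\eta$, because $d\le2t^{-1/3}$.

So regular solutions whose initial second moments tend to zero form a Cauchy family for each $t$. Their tail functions are monotone and bounded by $1/t$. They therefore converge to the tail function of a measure $f_t^*$, which does not depend on the family and satisfies \eqref{dprof}. The bounds on $M_0$ and $M_2$ show that $x^bf_t$ converges narrowly for $0<b<2$. This gives unit mass. It also allows us to pass to the limit in \eqref{smol}, because $|K\,D\phi|\le C(xy)^{1/3}$ for $\phi\in C_c^1$.

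The class of regular solutions is invariant under the scaling $\la f_t,\phi\ra\mapsto a\la f_{at},\phi(\cdot/a)\ra$. Hence $f^*$ is invariant too, which means that $\hat f_t^*=f_1^*$. Finally, \eqref{J} gives $|\frac{d}{dt}\la f_t,\phi\ra|\le2M_{1/3}^2\le2t^{-4/3}$ for regular solutions, and the last assertion follows in the limit.
\end{proof}

\section{The stochastic problem}\label{s4}

Since $K\ge2$, the number of particles is dominated by that of Kingman's coalescent, which is finite at all positive times. The natural state space for a process issued from dust is therefore $\Sc$.

\begin{defn}
A \emph{standard coalescent} is a right-continuous Markov process $(\mu_t)_{t>0}$ on $\Sc$, with semigroup $P_t$, whose largest mass tends to zero in probability as $t\to0$.
\end{defn}

\begin{thm}\label{main}
For the kernel \eqref{kernel}, a standard coalescent $(\mu_t^*)_{t>0}$ exists and is unique in law. It has the following properties.
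\begin{enumerate}
\item[(i)] Let $\mu^k$ be coalescents started from configurations in $\Sc$ whose largest masses tend to zero. For every $s>0$, $\mu^k$ converges in law to $\mu^*$ in the Skorokhod space $D([s,\infty),\Sc)$. The first time at which only one particle is left also converges in law.
\item[(ii)] Let $\Phi:\Sc\to\mathbb R$ be bounded and $1$-Lipschitz for $d$. For $\mu\in\Sc$ and $t\ge M_2(\mu)^{1/24}$,
\[
|P_t\Phi(\mu)-\E\Phi(\mu_t^*)|\le Ce^{t/14}M_2(\mu)^{1/252}.
\]
\item[(iii)] For $t\le1$ we have $\E\,d(\hat\mu_t^*,F_*)\le Ct^{1/2}$. Almost surely, $tM_0(\mu_t^*)\to M_0(F_*)$ as $t\to0$.
\end{enumerate}
\end{thm}

The proof rests on a law of large numbers that remains valid as long as there are many particles, however many there were at the start.

\begin{thm}\label{lln}
Let $(\mu_t)$ be the coalescent started from $\mu_0\in\Sc$, and let $M_2(\mu_0)\le\eta$. For $0<t\le1$,
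\[
\E\,d(\hat\mu_t,F_*)\le C\big(t^{1/2}+(\eta/t)^{1/45}\big).
\]
\end{thm}

The plan is to cut the evolution at a small time $s$.
\begin{itemize}
\item By Theorem \ref{lln}, two systems started from very fine dust are at $d$-distance about $s^{1/6}$ at time $s$. They then have about $1/s$ particles.
\item By Lemma \ref{lip} below, the rest of the evolution multiplies this distance by at most $Cs^{-1/14}$.
\end{itemize}
Both steps use the same inequality for the kernel, Lemma \ref{first}.

\subsection{A priori bounds for the particle system}
Write $n_t=M_0(\mu_t)$ for the number of particles, and put
\[
\tau=\inf\{t>0:\ n_t>1+2/t\}.
\]
Along every path $M_2$ is nondecreasing, while $M_0$ and $M_{-1/3}$ are nonincreasing.

\begin{lem}\label{apriori}
Let $M_2(\mu_0)\le\eta$. For all $t>0$,
\begin{equation}\label{ap1}
\E n_t\le1+1/t,\qquad \Prob(\tau\le t)\le Ce^{-1/(6t)},\qquad \E M_2(\mu_t)\le C(\eta+t).
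\end{equation}
For $\eta\le u\le1$,
\begin{equation}\label{ap2}
\E\int_u^{2u}\mathbf 1_{t<\tau}M_{-1/3}(\mu_t)\,dt\le Cu^{-1/3}.
\end{equation}
In particular, $\E[\mathbf 1_{t<\tau}M_{-1/3}(\mu_t)]\le Ct^{-4/3}$ for $2\eta\le t\le1$.
\end{lem}

\begin{proof}
The total jump rate $R$ is at least $n(n-1)$. Hence $\frac{d}{dt}\E(n_t-1)\le-(\E(n_t-1))^2$, which gives the first bound.

Let $T_k$ be the first time with at most $k$ particles. It is stochastically dominated by $\sum_{j>k}e_j/(j(j-1))$, where the $e_j$ are independent standard exponential variables. Since $(1-a)^{-1}\le e^{4a/3}$ for $0\le a\le\frac14$, we have $\E e^{k^2T_k/4}\le e^{k/3}$. Thus $\Prob(T_k>2/k)\le e^{-k/6}$. If $\tau\le t$, then $n_s>1+2/s$ for some $s\le2t$. In that case $T_k>2/k$ for $k=\lceil2/s\rceil\ge1/t$. Summing over $k$ gives the second bound.

The third bound is trivial for $t\ge1$. For $t\le1$, the function $y=\E M_2(\mu_t)$ satisfies
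\[
\dot y\le1+\E[M_{2/3}M_{4/3}]\le1+\E(n_tM_2)^{1/3}\le1+(2y/t)^{1/3}.
\]
Hence $\frac{d}{dt}(y+t)^{2/3}\le Ct^{-1/3}$, and the bound follows.

For \eqref{ap2}, note that $n^2+M_{1/3}M_{-1/3}=\iint K\,d\mu\,d\mu=2R+2n$. By \eqref{hol} we get $M_{-1/3}\le M_2^{2/3}(2R+1)$. The expectation of $\int_u^{2u}\mathbf 1_{t<\tau}M_2^{2/3}R\,dt$ equals the expected sum of $M_2(\mu_{t-})^{2/3}$ over the jump times $t\in(u,2u]$ with $t\le\tau$. There are at most $3/u$ such jumps. So this expectation is at most
\[
(3/u)\,\E M_2(\mu_{2u})^{2/3}\le Cu^{-1/3}.
\]
The remaining term is at most $u$. The last assertion follows from the monotonicity of $M_{-1/3}$.
\end{proof}

\subsection{Dependence on the initial configuration}
From now on $\theta=\frac1{14}$.

\begin{lem}\label{first}
For all $x,y>0$,
\[
K(x,y)\big(\omega(x+y)-\omega(x)\big)+|\partial_xK(x,y)|\,J(x,y)\le\theta\,\omega(x).
\]
\end{lem}

\begin{proof}
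By homogeneity take $x=1$ and $y=r=\rho^3$. Then $\partial_xK=\frac16(\rho^{-1}-\rho)$, and we must bound
\[
h=K\big((1+r)^{-1/3}-1\big)+\tfrac14|\rho-\rho^{-1}|\,J(1,r).
\]
For $r\ge1$ we have $(1+r)^{-1/3}\le\rho^{-1}$ and $J\le\frac53$. Therefore
\[
h\le\frac{\rho-1}{\rho}\Big(-K+\frac5{12}(\rho+1)\Big)\le0 .
\]
For $r\le1$ we use $(1+r)^{-1/3}-1\le-\frac r3+\frac29r^2$, $J\le\rho^2+\frac23r$ and $Kr\le2\rho$. These give
\[
h\le\tfrac14(\rho-\rho^3)-\tfrac13\rho^3(1+\rho)+\tfrac49\rho^4\le\tfrac14\rho-\tfrac{17}{36}\rho^3\le\tfrac16\sqrt{3/17}<\tfrac1{14}.\qedhere
\]
\end{proof}

The next proof is an iteration of the dual equation of the particle system, in the spirit of path coupling \cite{BD}.

\begin{lem}\label{lip}
Let $\Phi$ be $1$-Lipschitz for $d$, and let $\mu,\tilde\mu\in\Sc$ have at most $N$ particles. Then
\[
|P_t\Phi(\mu)-P_t\Phi(\tilde\mu)|\le Ce^{\theta t}N^\theta d(\mu,\tilde\mu).
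\]
\end{lem}

\begin{proof}
In this proof the total mass is allowed to vary. Extend $\Phi$ to a $1$-Lipschitz function on all finite configurations. Let $\mathcal C_n$ be the set of configurations with at most $n$ particles. We view functions on $\mathcal C_n$ as symmetric functions on $[0,\infty)^n$, where a zero mass means an absent particle. Such a function $\Psi$ is $L$-Lipschitz for $d$ exactly when it is continuous, locally Lipschitz in $(0,\infty)^n$, and satisfies $|\partial_i\Psi|\le L\omega(x_i)$ almost everywhere.

Only finitely many states can be reached from $\mu$ and $\tilde\mu$. So we may replace $K$ by $K\wedge\Lambda$, with $\Lambda$ large, without changing the two chains. The truncated kernel is still at least $2$. It satisfies Lemma \ref{first} almost everywhere, since its derivative vanishes where $K>\Lambda$.

Put $L_1=L_2=1$ and
\[
L_n=\prod_{k=3}^n\Big(1-\frac{\theta}{k-2}\Big)^{-1}\le Cn^\theta .
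\]
Suppose that $\Psi$ is $L_n$-Lipschitz on $\mathcal C_n$ for each $n\le N$, and let $h\le1/(N^2\Lambda)$. We claim that $\Psi+h\LL\Psi$ is $(1+h\theta)L_n$-Lipschitz on $\mathcal C_n$ for each $n\le N$.

For a configuration $\chi=(x_1,\dots,x_n)$ we have $|\Psi(\chi^{ij})-\Psi(\chi)|\le L_nJ(x_i,x_j)$. As the kernel is bounded, $\LL\Psi$ is continuous up to the boundary, where it agrees with its values on $\mathcal C_{n-1}$. In the interior, with $K_{kl}=K(x_k,x_l)$,
\begin{align*}
\partial_i(\Psi+h\LL\Psi)={}&\Big(1-h\sum_{k<l}K_{kl}\Big)\partial_i\Psi+h\sum_{k<l}K_{kl}\,\partial_i\big[\Psi(\chi^{kl})\big]\\
&+h\sum_{j\ne i}\partial_xK(x_i,x_j)\big(\Psi(\chi^{ij})-\Psi(\chi)\big).
\end{align*}
If $i\notin\{k,l\}$, then $|\partial_i[\Psi(\chi^{kl})]|\le L_{n-1}\omega(x_i)$, and the rates of these pairs add up to at least $(n-1)(n-2)$. For the pair $\{i,j\}$ we have $|\partial_i[\Psi(\chi^{ij})]|\le L_n\omega(x_i+x_j)$. Lemma \ref{first} now gives, for $n\ge2$,
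\[
|\partial_i(\Psi+h\LL\Psi)|\le\omega(x_i)\big[L_n+h\theta(n-1)L_n-h(n-1)(n-2)(L_n-L_{n-1})\big].
\]
The bracket equals $L_n$ for $n\ge3$ and $1+h\theta$ for $n=2$. The case $n=1$ is trivial, so the claim holds.

Apply the claim $k$ times with $h=t/k$. On the finite set of reachable states, $(1+\frac tk\LL)^k\Phi\to P_t\Phi$ as $k\to\infty$, and the lemma follows.
\end{proof}

\subsection{Distance to the mean-field solution and proof of Theorem \ref{lln}}

\begin{proof}[Proof of Theorem \ref{lln}]
We have to show that
\begin{equation}\label{goal}
\E\,d(\mu_t,f_t^*)\le C\big(t^{1/6}+t^{-1/3}(\eta/t)^{1/45}\big).
\end{equation}
The bound $d(\mu_t,f_t^*)\le n_t^{1/3}+t^{-1/3}$ and \eqref{ap1} settle the case $t\le2\eta$. With H\"older's inequality they also show that the event $\{\tau\le t\}$ contributes at most $Ct^{1/6}$. So let $2\eta<t\le1$.

Let $(f_s)_{s\ge\eta}$ solve \eqref{smol} with $f_\eta=\mu_\eta$. This is a time shift of a regular solution, and it depends only on $\mu_\eta$, which takes finitely many values. By \eqref{m2} and \eqref{ap1}, $\E M_2(f_s)\le Cs$. Since $\dot M_0\le-M_0^2$, we have $M_0(f_s)\le1+2/s$ whenever $\tau>\eta$. Corollary \ref{prof} and Jensen's inequality give
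\[
\E\,d(f_t,f_t^*)\le\E\,d(f_t,f^*_{t-\eta})+d(f^*_{t-\eta},f_t^*)\le Ct^{-1/3}(\eta/t)^{1/45}.
\]
It remains to prove
\begin{equation}\label{goal2}
\E\big[\mathbf 1_{t<\tau}\,d(\mu_t,f_t)\big]\le Ct^{1/6}.
\end{equation}

\emph{Step 1: a smoothed distance.} For $s\ge\eta$ and a configuration $\mu$, put
\begin{gather*}
H(x)=\mu((x,\infty))-f_s((x,\infty)),\qquad A(x)=s^{-1/2}(1+x/s)^{-4/3},\\
Y(s,\mu)=\int_0^\infty\omega\sqrt{H^2+A^2}\,dx\ \ge\ d(\mu,f_s).
\end{gather*}
Let $S=H/\sqrt{H^2+A^2}$ and $\phi(x)=\int_0^x\omega S$. We have $|S|\le1$, $SH\ge|H|-A$ and $|\partial_sA|\le A/s$. For every real $\Delta$,
\[
\sqrt{(H+\Delta)^2+A^2}-\sqrt{H^2+A^2}\le S\Delta+\frac{\Delta^2}{2A}.
\]
When the particles $x_i$ and $x_j$ merge, $H$ changes by a function $\Delta_{ij}$. It equals $-1$ on $(0,x_i\wedge x_j)$, equals $1$ on $[x_i\vee x_j,x_i+x_j)$, and vanishes elsewhere. Note that $\int\omega S\Delta_{ij}=D\phi(x_i,x_j)$ and
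\[
\sum_{i<j}K\,D\phi(x_i,x_j)=\frac12\iint K\,D\phi\,d\mu\,d\mu-\sum_iD\phi(x_i,x_i).
\]
Define $\A$ as in \eqref{dual}, with the measure $\bar f=\frac12(\mu+f_s)$. Using \eqref{smol} and \eqref{J} we find
\begin{equation}\label{gen}
(\partial_s+\LL)Y\le\la\mu-f_s,\A\phi\ra+2M_{2/3}(\mu)+\int\frac{\omega A}{s}+\sum_{i<j}K(x_i,x_j)\int\frac{\omega\Delta_{ij}^2}{2A}.
\end{equation}

\emph{Step 2: the drift.} The function $\A\phi$ is absolutely continuous and vanishes at $0$. Hence $\la\mu-f_s,\A\phi\ra=\int H(\A\phi)'\,dx$, where
\[
(\A\phi)'(x)=\int\Big[K\big(\phi'(x+y)-\phi'(x)\big)+\partial_xK\,D\phi\Big]\bar f(dy).
\]
We use $-H\phi'\le-\omega|H|+\omega A$ in the term containing $\phi'(x)$, and absolute values in the other terms. By Lemma \ref{first} and \eqref{Kb},
\begin{align*}
\la\mu-f_s,\A\phi\ra&\le\theta M_0(\bar f)\,Y+\int\omega A\big(x^{1/3}M_{-1/3}(\bar f)+x^{-1/3}M_{1/3}(\bar f)\big)dx\\
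&\le\theta M_0(\bar f)\,Y+Cs^{1/2}M_{-1/3}(\bar f)+Cs^{-1/6}M_{1/3}(\bar f).
\end{align*}

\emph{Step 3: the remaining terms.} We have $\int\omega A=Cs^{1/6}$ and $\omega/A\le Cs^{1/2}(x^{-1/3}+s^{-4/3}x)$. So the last term of \eqref{gen} is at most
\begin{multline*}
Cs^{1/2}\sum_{i<j}K(x_i,x_j)\big((x_i\wedge x_j)^{2/3}+s^{-4/3}x_ix_j\big)\\
\le Cs^{1/2}M_{1/3}(\mu)^2+Cs^{-5/6}\big(1+M_{2/3}(\mu)M_{4/3}(\mu)\big).
\end{multline*}
Now take $\mu=\mu_s$ with $\eta\le s\le1$ and $s<\tau$. Both $\mu_s$ and $f_s$ have $M_0\le1+2/s\le3/s$. By \eqref{hol},
\begin{equation}\label{drift}
(\partial_s+\LL)Y\le\Big(\theta+\frac1{7s}\Big)Y+\mathcal E_s,
\end{equation}
where
\[
\mathcal E_s=Cs^{-5/6}\Big(1+\frac{M_2(\mu_s)}{s}\Big)+Cs^{1/2}\big(M_{-1/3}(\mu_s)+M_{-1/3}(f_s)\big).
\]
The solution $f$ satisfies the analogue of \eqref{ap2}. Indeed, $M_{1/3}M_{-1/3}\le-2\dot M_0$ and $M_2$ is nondecreasing, so on $\{u<\tau\}$
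\[
\int_u^{2u}M_{-1/3}(f_s)\,ds\le\frac6u\,M_2(f_{2u})^{2/3}.
\]
Together with Lemma \ref{apriori}, this gives
\begin{equation}\label{err}
\E\int_u^{2u}\mathbf 1_{s<\tau}\,\mathcal E_s\,ds\le Cu^{1/6},\qquad \eta\le u\le1 .
\end{equation}

\emph{Step 4: summation over scales.} Given $\mu_\eta$, the chain has finitely many states and $Y$ is $C^1$ in $s$. On $\{\tau>\eta\}$ apply Dynkin's formula to $s^{-1/7}e^{-\theta s}Y(s,\mu_s)$ between the times $\eta$ and $t\wedge\tau$. We have $Y(\eta,\mu_\eta)=C\eta^{1/6}$ and $\frac16-\frac17=\frac1{42}$. Hence \eqref{drift} and \eqref{err} yield
\[
t^{-1/7}\,\E\big[\mathbf 1_{t<\tau}Y(t,\mu_t)\big]\le C\eta^{1/42}+C\sum_{k\ge0:\ 2^k\eta\le t}(2^k\eta)^{1/42}\le Ct^{1/42}.
\]
This proves \eqref{goal2}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: the dust is forgotten.} Let $\mu,\tilde\mu\in\Sc$ have second moments at most $\eta\le1$, and run two independent coalescents from them. Let $\Phi$ be $1$-Lipschitz for $d$, and let $s\le t\wedge1$. By the Markov property and Lemma \ref{lip},
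\[
|P_t\Phi(\mu)-P_t\Phi(\tilde\mu)|\le Ce^{\theta t}\,\E\big[(n_s\vee\tilde n_s)^\theta d(\mu_s,\tilde\mu_s)\big].
\]
On the event $\{n_s\vee\tilde n_s\le3/s\}$ we use \eqref{goal} for both systems. On its complement the integrand is at most $2(n_s\vee\tilde n_s)^{1/2}$. By \eqref{ap1} and the Cauchy--Schwarz inequality, the complement contributes at most $Cs^{-1/2}e^{-1/(12s)}$. The expectation is therefore bounded by
\[
Cs^{-1/14}\big(s^{1/6}+s^{-1/3}(\eta/s)^{1/45}\big).
\]
Choose $s=\eta^{1/24}$. Since $\frac1{24}(\frac16-\frac1{14})=\frac1{252}$ and $\frac1{45}-\frac1{24}(\frac1{14}+\frac13+\frac1{45})>\frac1{252}$, we obtain
\begin{equation}\label{cauchy}
|P_t\Phi(\mu)-P_t\Phi(\tilde\mu)|\le Ce^{\theta t}\eta^{1/252},\qquad t\ge\eta^{1/24}.
\end{equation}

\emph{Step 2: existence and convergence.} Let $\mu^k$ be as in (i), and fix $t>0$. The sets $\{M_{-1/3}\le a\}$ are compact in $\Sc$. For small $s\le t$ and large $k$, Lemma \ref{apriori} and the monotonicity of $M_{-1/3}$ give
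\[
\Prob\big(M_{-1/3}(\mu_t^k)>a\big)\le Ce^{-1/(6s)}+Cs^{-4/3}/a .
\]
Hence the laws of $\mu_t^k$ are tight in $\Sc$. The metric $d$ is continuous on $\Sc$ and generates its Borel sets, so bounded $d$-Lipschitz functions separate laws. By \eqref{cauchy} the laws of $\mu_t^k$ converge to a law $\pi_t$, which does not depend on the sequence.

A coalescent started in $\Sc_n$ is a chain on the partitions of $\{1,\dots,n\}$. Its rates and its block masses depend continuously on the initial masses. Hence the law of its path, and its law at each fixed time, depend continuously on the initial state. It follows that $\pi_sP_{t-s}=\pi_t$, so there is a Markov process $(\mu_t^*)_{t>0}$ with these marginals. It also follows that $\mu^k\to\mu^*$ in $D([s,\infty),\Sc)$.

By \eqref{ap1}, $\E M_2(\mu_t^*)\le Ct$, so $\mu^*$ is standard. The set $\Sc_1$ is open and closed, so $\Prob(\mu_t^k\in\Sc_1)\to\pi_t(\Sc_1)$ for every $t$. This proves (i). Letting $M_2(\tilde\mu)\to0$ in \eqref{cauchy} proves (ii).

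\emph{Step 3: uniqueness.} Let $(\mu_t)$ be any standard coalescent, and let $\Phi$ be bounded and $1$-Lipschitz for $d$. Then $\E\Phi(\mu_t)=\E P_{t-s}\Phi(\mu_s)$, and $M_2(\mu_s)\to0$ in probability as $s\to0$. By (ii) and dominated convergence,
\[
\E\Phi(\mu_t)-\E\Phi(\mu_{t-s}^*)\to0 .
\]
The process $\mu^*$ almost surely does not jump at time $t$, so $\mu_t$ has law $\pi_t$. Two Markov processes with the same marginals and the same semigroup have the same law.

\emph{Step 4: small times.} The first part of (iii) follows from Theorem \ref{lln} and Fatou's lemma. For the second part, put $\chi_t(x)=\min(1,t^{-1/3}x^{2/3})$. Then $|\chi_t'|\le t^{-1/3}\omega$ and $0\le1-\chi_t\le t^{1/6}x^{-1/3}$. Hence
\[
Z_t:=\big|tM_0(\mu_t^*)-\la F_*,\chi_t\ra\big|\le t^{-1/3}d(\hat\mu_t^*,F_*)+t^{1/6}M_{-1/3}(\hat\mu_t^*).
\]
Passing to the limit in Lemma \ref{apriori}, we obtain $\E[Z_t\wedge1]\le Ct^{1/6}$. Thus $Z_t\to0$ almost surely along each sequence $t=q^k$ with $0<q<1$. Also $\la F_*,\chi_t\ra\to M_0(F_*)$. Since $M_0(\mu_t^*)$ is monotone in $t$, letting $q\to1$ along a sequence completes the proof.
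\end{proof}

\section{Summary, discussion and open directions}\label{s5}

We have shown that the coalescent with Brownian rates can leave the dust state in only one way. Thus the final stage of Brownian coagulation in a large mean-field system is random, but its law does not depend on the initial size distribution. The argument rests on two observations.
\begin{itemize}
\item A first-order metric gives only a growth estimate, which cannot erase a discrepancy of order one. Test functions with one more derivative, as in \cite{Sk}, give decay. This decay is needed only for the deterministic equation, and any positive rate would suffice.
\item For the particle system no decay is needed. It is enough that errors grow more slowly than the square root of the number of particles. The same condition keeps the accumulated noise in Theorem \ref{lln} at the order $t^{1/2}$.
\end{itemize}

The exponent $\frac12$ in Theorem \ref{main}(iii) is the natural size of fluctuations among $1/t$ particles. The exponents $\frac1{15}$, $\frac1{45}$ and $\frac1{252}$ come from crude choices, and we do not expect them to be sharp.

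Several questions are not answered here. We have treated the entrance from pure dust, and not the whole entrance boundary, where dust may coexist with infinitely many particles of positive mass. The inequalities in Lemmas \ref{one} and \ref{first} are specific to \eqref{kernel}, so Aldous's question for other kernels, including those of \cite{Fo2}, requires new estimates. Finally, we have no explicit description of the limit law of the coagulation time.

\appendix
\section{Technical computations from Section \ref{s3}}\label{app}

\begin{proof}[Proof of Lemma \ref{one}]
Replacing $\phi$ by $z\mapsto x^{-2}\phi(xz)$, we may take $x=1$ and $y=r=\rho^3$. Put $\psi=\phi''$ and $g(z)=z\phi'(z)-\phi(z)$, so that $|\psi|\le\Omega$ and $|g|\le z^2\Omega$. At the point $(1,r)$ define
\begin{align*}
K_1&=\partial_xK=\tfrac16(\rho^{-1}-\rho),&K_2&=\partial_x^2K=\tfrac19(2\rho-\rho^{-1}),\\
K_3&=2K_1+K_2=\tfrac19(2\rho^{-1}-\rho),&K_4&=K-K_1=1+\tfrac23\rho+\tfrac13\rho^{-1}.
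\end{align*}
We will use the elementary bounds
\begin{equation}\label{el}
\rho^4\le\rho^2+0.54\,r^{3/2},\qquad K_1r\le\tfrac1{24},\qquad 1.94\le K_4,\qquad \tfrac23K\le K_4\le2K .
\end{equation}
The first holds because the maximum of $\rho^{-1/2}-\rho^{-5/2}$ is $\frac45\,5^{-1/4}<0.54$.

\emph{Step 1: identities.} By Taylor's formula, with $\ell=1\wedge r$ and $m=1\vee r$,
\[
D\phi(1,r)=g(\ell)+\ell\int_\ell^m\psi+\int_m^{1+r}(1+r-z)\psi(z)\,dz .
\]
Also $\partial_xD\phi=\int_1^{1+r}\psi$ and $\partial_xD\phi-D\phi=\int_r^{1+r}(z-r)\psi(z)\,dz-g(1)$. For $r\ge1$ these formulas give
\begin{align*}
\T_1\Theta(1)&=K\big(\psi(1+r)-\psi(1)\big)+K_2g(1)+K_3\int_1^{1+r}\psi-K_2\int_0^1v\psi(r+v)\,dv,\\
\T_2\Theta(1)&=-K_4g(1)+K_1\int_1^{1+r}\psi+K_4\int_0^1v\psi(r+v)\,dv .
\end{align*}
For $r<1$ they give
\begin{align*}
\T_1\Theta(1)&=K\big(\psi(1+r)-\psi(1)\big)+K_2Q+\int_0^r\big(2K_1+K_2(r-v)\big)\psi(1+v)\,dv,\\
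\T_2\Theta(1)&=-K_4Q+\int_0^r\big(K-K_4(r-v)\big)\psi(1+v)\,dv .
\end{align*}
Here $Q=r\phi'(1)-\phi(r)$. With $a=\max(r,\frac19)$ it has the two representations
\[
Q=g(r)+r\int_r^1\psi=\frac ra\Big(g(1)-\int_a^1(z-a)\psi(z)\,dz\Big)+r\int_r^a\frac{g(z)}{z^2}\,dz .
\]
We use the first in $\T_1\Theta$ and the second in $\T_2\Theta$. Only values of $\phi$ on $[\ell,1+r]$ occur.

Take $\kappa_1=K$ and $\kappa_2=K_4\min(1,9r)$. For $r<1$ we have $K_1\ge0$ and $0\le K-K_4(r-v)\le K$. Taking absolute values, we obtain
\[
|\T_j\Theta(1)+\kappa_j\T_j\phi(1)|\le\kappa_j\Omega(1)+U_j .
\]
For $r\ge1$,
\begin{align*}
U_1&=K\big(\Omega(1+r)-\Omega(1)\big)+K_2\Omega(1)+|K_3|\int_1^{1+r}\Omega+K_2\int_0^1v\Omega(r+v)\,dv,\\
U_2&=-K_4\Omega(1)+|K_1|\int_1^{1+r}\Omega+K_4\int_0^1v\Omega(r+v)\,dv .
\end{align*}
For $r<1$,
\begin{align*}
U_1&=K\big(\Omega(1+r)-\Omega(1)\big)+|K_2|\Big(r^2\Omega(r)+r\int_r^1\Omega\Big)+\big(2K_1r+\tfrac12|K_2|r^2\big)\Omega(1),\\
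U_2&=K_4\frac ra\Big(\int_a^1(z-a)\Omega(z)\,dz-\Omega(1)\Big)+K_4r\int_r^a\Omega+K\int_1^{1+r}\Omega .
\end{align*}
These expressions are linear in $\Omega$. It suffices to treat $\Omega=1$ and $\Omega=z^{-3/2}$.

\emph{Step 2: the weight $\Omega=1$.} We show that $U_1\le\frac13+0.06r^{3/2}$ and $U_2\le0.09r^{3/2}$.

For $r\ge1$ we have $9U_1=3\rho-\frac3{2\rho}+|\rho^4-2\rho^2|$. If $\rho\ge\sqrt2$, then by \eqref{el} this is at most $3\rho-\rho^2+0.54r^{3/2}\le\frac94+0.54r^{3/2}$. If $1\le\rho\le\sqrt2$, it is at most $3\rho$, and $3\rho\le3+0.54\rho^{9/2}$ by Bernoulli's inequality. For $r<1$ we have $|K_2|r\le\frac19$, so $U_1\le\frac32|K_2|r+2K_1r\le\frac14$.

For $r\ge1$ we have $U_2\le|K_1|r=\frac16(\rho^4-\rho^2)\le0.09r^{3/2}$. For $\frac19\le r<1$,
\[
U_2=K_1r-\tfrac12K_4(1-r^2)\le0,
\]
because $K_1r=\frac16\rho^2(1-\rho^2)\le\frac16(1-r^2)$. For $r<\frac19$ we have $U_2\le(-\frac92+\frac19)K_4r+Kr\le0$.

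\emph{Step 3: the weight $\Omega=z^{-3/2}$.} Put $b=(1+r)^{-1/2}$ and $w=r/(1+r)=1-b^2$. We show that $U_1\le0.25-1.7w$ and $U_2\le0.56-2.5w$. Note that
\[
\int_1^{1+r}\Omega=2(1-b)\le r,\qquad \int_0^1v\Omega(r+v)\,dv\le b^2r^{-1/2}.
\]

Let $r\ge1$. Then
\[
-K+K_2+2|K_3|=\max\Big(-1-\frac{\rho}{18}-\frac{19}{18\rho},\ -1-\frac\rho2-\frac1{6\rho}\Big)\le-1.48 .
\]
Since $K\le1+\rho$, we have $Kb\le\sqrt2$. Also $K_2r^{-1/2}\le\frac29$. Hence
\[
U_1\le-1.48+1.64b^2\le0.25-1.7w .
\]
Similarly, $-K_4+2|K_1|=-1-\frac\rho3-\frac2{3\rho}\le-1.94$ and $K_4r^{-1/2}\le2$. Hence
\[
U_2\le-1.94+2b^2\le0.56-2.5w .
\]

Let $r<1$. Then $K(b^3-1)\le-2w$, and so
\[
U_1\le-2w+|K_2|\big(3\sqrt r-2r+\tfrac12r^2\big)+\tfrac1{12}.
\]
If $K_2\ge0$, the middle term is at most $\frac19\cdot\frac32=\frac16$. If $K_2<0$, it is at most $\frac13\sqrt\rho\,(1-2\rho^2)\le\frac4{15}10^{-1/4}<\frac16$. Thus $U_1\le\frac14-2w$.

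It remains to bound $U_2$ for $r<1$. If $r<\frac19$, then $U_2\le K_4(2\sqrt r-7r)+Kr$. Moreover $K_4\le\frac43+\frac1{3\rho}$, $K_1r\le\frac16\rho^2$ and $2\sqrt r-6r\ge0$. Therefore
\begin{align*}
U_2+2.5w&\le K_4(2\sqrt r-6r)+K_1r+2.5r\\
&\le\big(\tfrac83\sqrt r-\tfrac{11}2r\big)+\big(\tfrac23\sqrt\rho-\tfrac{11}6\rho^2\big)\le\tfrac{32}{99}+\tfrac12\,11^{-1/3}<0.55 .
\end{align*}
If $\frac19\le r<1$, put $s=\sqrt r$. Here $1.94\le K_4\le2.02$ and
\[
U_2=K_4(1-4s+2s^2)+2K(1-b).
\]
We have $2K(1-b)\le1.2K_4w+K_1r$ and $2.5\le1.3K_4$. So
\[
U_2+2.5w\le K_4\big(1-4s+2s^2+2.5w\big)+\tfrac1{24}.
\]
Finally, $w\le\min(s^2,s/2)$. The resulting bound for the bracket is convex on $[\frac13,\frac12]$ and on $[\frac12,1]$. Its values at $s=\frac13,\frac12,1$ are $\frac16,\frac18,\frac14$. Hence $U_2+2.5w\le\frac{2.02}4+\frac1{24}<0.55$, and the proof is complete.
\end{proof}

\end{document}
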